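# Finite-time blow-up of viscous compressible flow at a no-slip wall from arbitrarily small energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** With slip boundary conditions, viscous compressible flows of small energy exist globally and have bounded density, even with vacuum and large oscillations. We prove that this fails for the no-slip condition. In every smooth bounded domain in two or three dimensions, we construct strong solutions of arbitrarily small energy whose density becomes infinite in finite time at one point of the wall. The velocity, temperature and magnetic field stay bounded. The result covers the full MHD system, the Navier–Stokes–Fourier system, and the barotropic system for every γ ≥ 1.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a smooth bounded domain. Let $L=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div}$, where $\mu>0$ and $2\mu+d\lambda\ge0$. For constants $R,c_v,\kappa,\nu>0$, consider

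$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho u)=0,\\
&\rho(u_t+u\cdot\nabla u)+\nabla P=Lu+\operatorname{curl}H\times H,\\
&c_v\rho(\theta_t+u\cdot\nabla\theta)+P\operatorname{div}u=\kappa\Delta\theta+2\mu|\mathbb Du|^2+\lambda(\operatorname{div}u)^2+\nu|\operatorname{curl}H|^2,\\
&H_t+\nu\operatorname{curl}\operatorname{curl}H=\operatorname{curl}(u\times H),\qquad \operatorname{div}H=0,
\end{aligned}\tag{1.1}
$$

with $P=R\rho\theta$ and

$$u=0,\qquad \partial_n\theta=0,\qquad H\cdot n=0,\qquad \operatorname{curl}H\times n=0\qquad\text{on }\partial\Omega.\tag{1.2}$$

For $d=2$ the fields are planar. The case $H=0$ is the Navier–Stokes–Fourier system.

We also treat the barotropic system: the first two equations with $H=0$ and $P=R\rho^\gamma$, $\gamma\ge1$. To cover both, write $P=R\rho^\gamma\theta$. For (1.1) we have $\gamma=1$, with $c_v$ arbitrary. In the barotropic case $\theta\equiv1$, $H\equiv0$, and their equations are omitted.

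Put $Z=(u,\theta,H)$. A *strong solution* on $[0,T']$ with exponent $q\in(d,6]$ satisfies

$$\rho\in C_tW^{1,q},\quad Z\in C_tH^2\cap L^2_tW^{2,q},\quad Z_t\in L^2_tH^1,\quad (\sqrt\rho\,u_t,\sqrt\rho\,\theta_t,H_t)\in L^\infty_tL^2 .$$

This is the standard class for local well-posedness with vacuum [16] and for continuation criteria [17, 18]. The *compatibility conditions* say that the initial values of $\rho u_t$ and $\rho\theta_t$, computed from the equations, lie in $\sqrt{\rho_0}\,L^2$.

### Previous results

**Global existence.** Following Hoff [2], small-energy global solutions with vacuum and large oscillations were constructed in $\mathbb R^3$ [3, 4] and under slip conditions [5, 6]. Chen, Chen and Wang [1] did this for (1.1) with slip. They prove $\rho\le2\hat\rho$ if $\rho_0<\hat\rho$ and the energy is small. Their threshold depends on the data only through $\hat\rho$, $\sup\theta_0$ and $\|(\nabla u_0,\nabla H_0)\|_2$.

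The no-slip results are weaker:

- Matsumura and Nishida [7] require smallness in $H^3$.
- Perepelitsa [8] requires positive density, Hölder regularity at the wall, and a restriction on the viscosities.
- Fan and Li [9] allow interior vacuum, but require a positive lower bound and an $H^2$ bound for $\rho_0$ near the wall.
- Wang and Zhong [10] obtain weak solutions in a half-plane with only an $L^p$ bound on $\rho$.

**Blow-up.** Smooth implosions are known for the three-dimensional barotropic system [11, 12] and, by Gu and Huang [13], for the Navier–Stokes–Fourier system. They perturb Euler implosions, require an adiabatic exponent below $1+2/\sqrt3$, and have unbounded velocity. The non-existence theorems in [14] need an open vacuum region and no heat conduction, and do not describe the singularity. Vaigant's example [15] uses an external force.

### New results

**Theorem 1.** *Let $x_0\in\partial\Omega$. Let $\bar\rho$ and $\bar Z=(\bar u,\bar\theta,\bar H)$ be smooth on $\overline\Omega$, with $\bar\rho,\bar\theta>0$, $\operatorname{div}\bar H=0$ and (1.2). There are $T_0,C>0$ with the following property. Let*

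$$0<T\le T_0,\qquad \alpha=T^2,\qquad q=\frac d{1-\alpha/2},\qquad 0<\ell\le T^2 .$$

*Then there is a solution on $[0,T)$, strong with exponent $q$ on each $[0,T']$ with $T'<T$, such that:*

**(a)** *The initial density equals $\bar\rho$ outside $B(x_0,4\ell)$, satisfies $0\le\rho_0\le\bar\rho$, and vanishes only at $x_0$. Moreover $(\theta_0,H_0)=(\bar\theta,\bar H)$. If $d=3$ then $u_0=\bar u$, and if $d=2$ then $\|u_0-\bar u\|_{H^1}\le C\ell$. The compatibility conditions hold.*

**(b)** *The density blows up at time $T$:*

$$C^{-1}\Big(1+\frac\alpha{T-t}\Big)\le\|\rho(t)\|_\infty^\gamma\le C\Big(1+\frac\alpha{T-t}\Big).$$

**(c)** *For all $t<T$ we have $\rho^\gamma\le C\max\{1,(\ell/|x-x_0|)^\alpha\}$. Also $\sup_{t<T}\|Z(t)-\bar Z\|_{W^{1,5}}\to0$ as $T\to0$, uniformly in $\ell$.*

*It is the only strong solution with these data.*

Take $(\bar\rho,\bar Z)=(1,0,1,0)$, fix $T$, and let $\ell\to0$.

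**Corollary 2.** *For some fixed $q>d$, finite-time blow-up occurs for data with $\rho_0\in W^{1,q}$, $0\le\rho_0\le1$, $\theta_0=1$, $H_0=0$, and arbitrarily small energy relative to the constant state. For $d=3$ the fluid is initially at rest.*

With slip conditions, the same three-dimensional data give a global solution with bounded density [1, Theorem 1.3], up to the normalization of the total mass there. By (c), the $L^\infty$ norm of $\rho$ in the criteria [17, 18] cannot be replaced by any finite $L^s$ norm under no-slip conditions.

The density bound of [1] fails even for smooth positive data.

**Theorem 3.** *Let $d=3$, $q_0\in(3,6]$, $\varepsilon>0$ and $\hat\rho<\infty$. There is $\rho_0\in C^\infty(\overline\Omega)$, with $0<\rho_0\le2$ and $\|\rho_0-1\|_2\le\varepsilon$, such that the data $(\rho_0,0,1,0)$ have no strong solution of exponent $q_0$ on $[0,\varepsilon]$ with $\rho\le\hat\rho$.*

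To my knowledge, Theorem 1 is the first unforced density blow-up with constant viscosities in each of these settings: small energy, bounded velocity and temperature, two dimensions, and arbitrary adiabatic exponent. The exponent $q$ is close to $d$. I do not prove blow-up from $C^\infty$ data.

### The mechanism

At distance $r$ from $x_0$, the velocity is approximately a compression $-a(r,t)x_de_d$ towards the wall. The rate $a$ is a sum, over all scales larger than $r$, of angular moments of the pressure. Pressure concentrated near the normal compresses the fluid at smaller scales, which then does the same. When about $1/\alpha$ scales cooperate, this overcomes the local restoring effect of the pressure.

The velocity formula is an analogue of the key lemma of Kiselev and Šverák [19]. Using a small exponent $\alpha$ to isolate the leading term is Elgindi's idea [20]. Constructing solutions from the singular time goes back to Merle [21]. Here we solve the continuity equation backward from a singular density, solve the parabolic equations forward, and apply Schauder's theorem.

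### Conventions

Take $x_0=0$ with inner normal $e_d$. Locally $\Omega=\{x_d>w(x')\}$, with $w(x')=O(|x'|^2)$.

Constants $C,c$ depend only on $\Omega$, $x_0$, the coefficients and $(\bar\rho,\bar Z)$. Four parameters $M,\epsilon_0,\zeta_*,\vartheta$ will be fixed in terms of such constants, and $T$ is chosen last. The letter $\eta$ denotes quantities that tend to zero as $T\to0$ with these parameters fixed, uniformly in everything else.

Put

$$S_r=\Omega\cap\{r\le|x|<2r\},\qquad [F]_r=r^{1-d/4}\|F\|_{L^4(S_r)}.$$

Hölder's inequality gives

$$\|F\|_{L^s(S_r)}\le Cr^{d/s-1}[F]_r\qquad(1\le s\le4).\tag{1.3}$$

We use standard elliptic theory [22]. For $1<s<\infty$, $L$ is an isomorphism $W_0^{1,s}\to W^{-1,s}$ and $W^{2,s}\cap W^{1,s}_0\to L^s$, and the Neumann problem has $W^{2,s}$ regularity. If $v\cdot n=0$ or $v\times n=0$ on $\partial\Omega$, then $\|v\|_{H^{k+1}}\le C(\|\operatorname{div}v\|_{H^k}+\|\operatorname{curl}v\|_{H^k}+\|v\|_2)$.

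## 2. The velocity induced by pressure near the wall

Let $\Psi_0(x)=(x',x_d-w(x'))$ and $\Psi(x)=|x|\Psi_0(x)/|\Psi_0(x)|$. For small $r_0$, the map $\Psi$ sends $\Omega\cap B_{2r_0}$ onto the upper half-ball and preserves $|x|$. It satisfies $|\nabla^j(\Psi-\mathrm{id})|\le C|x|^{2-j}$ for $j\le2$. Write $\tilde F=F\circ\Psi^{-1}$. Integrals in $y$ are over the upper half-space.

Up to a constant, the classical Poisson kernel of $L$ has columns

$$K^j(y)=2\mu\,h\,e_j+(\mu+\lambda)\,d\,h\,\frac{y_jy}{|y|^2},\qquad h(y)=\frac{y_d}{|y|^d}.$$

The field $d\,h\,y_jy/|y|^2=\delta_{jd}\,y/|y|^d-y\,\partial_jh$ is divergence free and has Laplacian $-2\nabla\partial_jh$. Hence, away from the origin,

$$LK^j=0,\qquad \operatorname{div}K^j=2\mu\,\partial_jh,\qquad K^j=0\ \text{ on }\{y_d=0\}.\tag{2.1}$$

By parity, homogeneity and $\mu+\lambda\ge0$, we have $\int K^j(y',s)\,dy'=c_je_j$ for $s>0$, with $c_j>0$. Put $\beta_j=c_j(\mu+(\mu+\lambda)\delta_{jd})$.

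**Lemma 4.** *Let $U\in H^1_0$ solve $LU=\nabla P+F$. Suppose $[\nabla P]_r\le N(r)$ for all $r>0$, where $|r\partial_r\log N|\le1/5$. Put $\Lambda=N(1)+\|F\|_4$. Then*

$$[\nabla^2U]_r\le C\big(N(r)+r^{1/4}\|F\|_4\big),\tag{2.2}$$

$$|\nabla U(x)-A(|x|)\otimes e_d|\le C\big(N(|x|)+\Lambda\big),\tag{2.3}$$

*where $A(r)=0$ for $r\ge r_0$, and otherwise*

$$A_j(r)=-\frac1{\beta_j}\int_{r<|y|<r_0}\nabla\tilde P\cdot K^j\,dy .$$

*Proof.* Hardy's inequality in $W^{1,4/3}_0$ gives $\|f\|_{W^{-1,4}}\le C\||x|f\|_4$. Apply the $W^{1,4}$ estimate to a solution $v$ of a Dirichlet problem, and then the $W^{2,4}$ estimate to each $x_iv$. This gives

$$\|v\|_{W^{1,4}}+\||x|\nabla^2v\|_4+\||x|\nabla v\|_\infty\le C\||x|Lv\|_4 .\tag{2.4}$$

Split $LU$ into its parts on $|x|<r$ and $|x|\ge r$. Use (2.4) for the first and the $W^{2,4}$ estimate for the second:

$$[\nabla^2U]_r\le Cr^{1-d/4}\big\|\min(1,|x|/r)\,LU\big\|_4\le C\sum_{k\in\mathbb Z}2^{-|k|/4}N(2^kr)+Cr^{1-d/4}\|F\|_4 .$$

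This proves (2.2). Since $\||x|LU\|_4\le C\Lambda$, (2.4) proves (2.3) for $|x|\ge r_0$. It also gives $L\tilde U=\nabla\tilde P+F'$ with $\|F'\|_4\le C\Lambda$.

Let $r<r_0$. Apply Morrey's inequality on the half-shell $r\le|y|\le2r$, and use that $\tilde U$ vanishes on its flat boundary. We get a vector $A'$ such that, on this half-shell,

$$|\nabla\tilde U-A'\otimes e_d|+r^{-1}|\tilde U-y_dA'|\le C(N(r)+\Lambda).\tag{2.5}$$

It remains to identify $A'$. Let $\chi_r=\chi(|y|/r)$ be smooth, zero for $|y|\le r$ and one for $|y|\ge2r$. Then $L(\chi_rK^j)$ is supported in the half-shell and is $O(r^{-d-1})$.

The function $I(s)=\int(\chi_rK^j)(y',s)\,dy'$ vanishes at $s=0$ and equals $c_je_j$ for $s\ge2r$. Integrating first in $y'$, we find

$$\int y_d\,L(\chi_rK^j)\,dy=\big(\mu\,\mathrm{Id}+(\mu+\lambda)e_d\otimes e_d\big)\int_0^\infty sI''(s)\,ds=-\beta_je_j .$$

Test the equation for $\tilde U$ with $(\chi_r-\chi_{r_0})K^j$. Both fields vanish on the flat boundary, so Green's identity has no boundary terms. By (2.4) and (2.5),

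$$-\beta_jA_j'=\int_{r<|y|<r_0}\nabla\tilde P\cdot K^j\,dy+O(N(r)+\Lambda).$$

Finally, $|\nabla U-\nabla\tilde U\circ\Psi|\le C|x||\nabla U|\le C\Lambda$. ∎

## 3. The profile

For a function $\Gamma$ homogeneous of degree zero, put

$$\Gamma_s(y)=\Gamma(y',e^{-s}y_d),\qquad k(s)=-\int_{\mathbb S^{d-1}_+}\Gamma_s\,\partial_dh,\qquad f(s)=e^{-\gamma s}k(s).$$

**Lemma 5.** *There is such a $\Gamma$, smooth on $\mathbb R^d\setminus\{0\}$, even in $y'$ and with $1\le\Gamma\le2$, for which $k,k'$ are bounded and the problem*

$$\zeta\Phi'(\zeta)=\int_0^\zeta f(\Phi(\xi))\,d\xi,\qquad \Phi(0)=0,$$

*has a solution on $[0,\infty)$ satisfying*

$$\frac c{1+\zeta}\le\Phi'(\zeta)\le\frac C{1+\zeta},\qquad e^{-\Phi(\zeta)/8}\le\frac C{(1+\zeta)^2}.\tag{3.1}$$

*Proof.* Take a nonzero $b\in C_c^\infty(\mathbb R;[0,1])$. Set $\Gamma=1+b(\log(|y'|/y_d))$ where the logarithm is defined, and $\Gamma=1$ elsewhere. Then $k$ and $k'$ are bounded.

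On the hemisphere, $-\partial_dh=d\,y_d^2-1$ has mean zero. The support of $\Gamma_s-1$ approaches the pole as $s\to+\infty$ and the equator as $s\to-\infty$. So $k$ is positive near $+\infty$ and negative near $-\infty$.

Translate $b$ so that the largest zero of $k$ is $-\delta$, where $0<\delta\le1$. With constants independent of $\delta$,

$$0<f(s)\le C(\delta+s)\quad(s\ge0),\qquad \int_1^2f\ge c .$$

Picard iteration solves $\Phi(\zeta)=\int_0^\zeta\log(\zeta/\xi)f(\Phi(\xi))\,d\xi$ globally, since the $n$-th increment is at most $(C\zeta)^n/(n!)^2$. The function $g=\zeta\Phi'$ is positive and increasing, so $\Phi$ increases to infinity.

Since $\Phi'\le C(\delta+\Phi)$, the point $\zeta_1$ with $\Phi(\zeta_1)=1$ satisfies $\zeta_1\ge c\log(1/\delta)$. From $(g^2)'=2\zeta\Phi'f(\Phi)$ we get

$$g(\infty)^2\ge2\zeta_1\int_1^2f\ge c\log(1/\delta).$$

Fix $\delta$ so that $g(\infty)>16$. Then $e^{-\Phi}\le C(1+\zeta)^{-16}$, and consequently $g(\infty)=\int_0^\infty f(\Phi)\,d\xi<\infty$. Together with $\Phi'(0)=f(0)>0$, this gives (3.1). ∎

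From now on $\tau=T-t$ is the backward time. Set $m=\frac16\min\bar\rho$ and $\omega=2\mu Rm^\gamma\bar\theta(0)/\beta_d$. For $r=|x|$, define

$$\Sigma=\max\{1,(\ell/r)^\alpha\},\qquad \zeta=\frac{\omega(\Sigma-1)\tau}\alpha,\qquad \varphi=\Phi(\zeta),\qquad a=\partial_\tau\varphi,\qquad W=\Sigma e^{-\varphi/8}.$$

Here $a$ is the intended compression rate, and $e^\varphi$ is the total compression between times $t$ and $T$. For $r\ge\ell$ we have $a=\varphi=0$ and $W=1$. For $r<\ell$ we have $d\zeta=-\omega\tau\Sigma\,dr/r$, so

$$a=\frac{\zeta\Phi'(\zeta)}\tau=\omega\int_r^\ell\Sigma f(\varphi)\,\frac{dr'}{r'}.\tag{3.2}$$

By (3.1) and $\alpha=T^2$,

$$|r\partial_r\varphi|\le CT,\qquad ra\le C\ell,\qquad W\le1+C\alpha a\le1+\frac{C\alpha}\tau,\qquad \int_0^TW\,d\tau\le CT .\tag{3.3}$$

Indeed, for $r<\ell$ we have $|r\partial_r\varphi|=(\omega\tau+\alpha\zeta)\Phi'$, $a\le C\Sigma\log(\ell/r)$, and $W\le1+C(\Sigma-1)(1+\zeta)^{-2}$.

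## 4. A compact convex set

Let $p=19/10$ if $d=3$ and $p=3/2$ if $d=2$. Then $W^{2,p}$ embeds compactly in $W^{1,5}$. Let $V$ consist of the $Z\in H^1$ with $\operatorname{div}H=0$ and with $u=0$, $H\cdot n=0$ on $\partial\Omega$. Put

$$\psi(r)=\min\{1,(\ell/r)^{1/8}+r^{1/8}\},\qquad \epsilon(s)=\epsilon_0\min\{1,e^{\vartheta(s-s_*)}\},\qquad s_*=\Phi(\zeta_*),$$

where $0<\epsilon_0\le1$ and $\zeta_*,\vartheta\ge1$.

Let $\mathcal K$ be the set of $Z\in C([0,T];V\cap W^{1,5})$ with the following properties.

**(K0)** $(\theta,H)(0)=(\bar\theta,\bar H)$, $\|u(0)-\bar u\|_{H^1}\le T$, and

$$\|Z\|_{L^\infty W^{2,p}}+\|Z_t\|_{L^2H^1}\le M,\qquad \|Z_t\|_{L^2L^5}\le1 .$$

**(K1)** For some $E_0(t)\ge1$ with $\|E_0\|_{L^2(0,T)}\le1$,

$$|\nabla u+a\,e_d\otimes e_d|\le E:=\epsilon(\varphi)a+E_0(t)\quad\text{a.e.}$$

**(K2)** $\displaystyle\int_0^T[\nabla^2u]_r\,dt\le\psi(r)$ for all $r>0$.

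**Lemma 6.** *If $M\ge\|\bar Z\|_{W^{2,p}}+1$ and $T$ is small, then $\mathcal K$ is nonempty, convex and compact in $C([0,T];W^{1,5})$. Its elements satisfy*

$$\sup_t\|Z(t)-\bar Z\|_{W^{1,5}}\le\eta .\tag{4.1}$$

*Proof.* The conditions are convex. They are closed by lower semicontinuity and Fatou's lemma, using the least admissible $E_0$ in (K1). Compactness follows from (K0) and Arzelà–Ascoli. Since $\|Z(t)-\bar Z\|_{H^1}\le T+M\sqrt T$, interpolation gives (4.1).

To exhibit an element, let $\chi_0=1$ on $[0,\frac12]$ and $\chi_0=0$ on $[1,\infty)$. Put

$$v=\chi_0(r/\ell)\,a\,(x_d-w(x'))\,e_d .$$

For $r<\ell$, (3.2) gives $|r\partial_ra|+|(r\partial_r)^2a|\le CW$. Also $a\le C$ for $r\ge\ell/2$. Hence

$$|\nabla v-a\,e_d\otimes e_d|+r|\nabla^2v|\le C(1+W)\mathbf 1_{r<\ell}.$$

By (3.3), $\bar u-v$ satisfies (K2), and (K1) with $E_0=C$.

Differentiating (3.2) shows that $a$, $W$, $\partial_\tau a$ and $r\partial_r\partial_\tau a$ are $O((\ell/r)^{1/10})$ for $r<\ell$. Therefore $\|v\|_{H^1}+\|v_t\|_{H^1}\le C\ell$ and $\|v\|_{W^{2,p}}\le\eta$. So $(\bar u-v,\bar\theta,\bar H)\in\mathcal K$. ∎

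## 5. The density, solved backward

Fix $Z\in\mathcal K$.

### Trajectories

For $|x|\le r_0$, integrate (K1) along a great-circle arc of radius $|x|$ from the wall to $x$. Using $ra\le C\ell$, we get

$$u=-a\,x_de_d+O(|x|E).\tag{5.1}$$

For $|x|>r_0$ this follows from (4.1).

Parametrize trajectories by backward time, so that $\dot X=-u$ and $X(0)$ is the position at $t=T$. Along a trajectory, (5.1) and (3.3) give

$$-CE\le\frac d{d\tau}\log|X|\le a+CE,\qquad |\dot\varphi-a|\le CT(a+E_0).$$

In particular $a\le2\dot\varphi+E_0$. Note that $\int_0^TE_0\le\sqrt T$. Define

$$D(s)=2\int_0^s\epsilon+\eta(1+s).$$

Let $x=X(\tau)$ and $\varphi=\varphi(|x|,\tau)$. Integration gives, for $0\le s\le\tau$,

$$\int_0^\tau\big(E+|\dot\varphi-a|\big)\le D(\varphi),\qquad \varphi(|X(s)|,s)\le\varphi+1,\qquad \Big|\log\frac{|X(s)|}{|x|}\Big|\le C(1+\varphi).\tag{5.2}$$

By (K2), $u\in L^1_tW^{2,4}$ away from the origin. By (K1), $u\in L^1_t\mathrm{Lip}$ on $\{\tau\ge\tau_0\}$ for each $\tau_0>0$. The bounds (5.2), first derived on $[s,\tau]$ with $s>0$, show that no trajectory reaches the origin as $s\to0$. Thus on all of $[0,T]$ the flow consists of $C^1\cap W^{2,4}_{\rm loc}$ diffeomorphisms of $\overline\Omega\setminus\{0\}$.

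Since $a=0$ for $r\ge\ell$,

$$\log\max\{|X|,\ell\}\ \text{ has total variation at most }\eta.\tag{5.3}$$

### Definition of the density

Let $\rho^\sharp$ be the value at time $T$ of the solution of the continuity equation with initial value $\bar\rho$. Let $\chi$ be a smooth cutoff at scale $\ell$, equal to one on $B_{2\ell}$ and zero outside $B_{3\ell}$. Define $\rho$ along trajectories by the continuity equation and the **final** value

$$\rho(\cdot,T)=\big(m(\Sigma\Gamma)^{1/\gamma}\big)^{\chi}\,(\rho^\sharp)^{1-\chi}.$$

Put $P=R\rho^\gamma\theta$.

**Lemma 7.** *If $\epsilon_0$ is a sufficiently small constant and $T$ is small, then*

$$c\,\Sigma e^{-2\gamma\varphi}\le\rho^\gamma,\qquad \rho+\rho^\gamma\le CW,\tag{5.4}$$

$$[\nabla\rho]_r+[\nabla\rho^\gamma]_r+[\nabla P]_r\le C\psi(r)W(r,\tau),\tag{5.5}$$

*and, for $|y|<\ell$,*

$$\big|\tilde P(y)-Rm^\gamma\bar\theta(0)\,\Sigma e^{-\gamma\varphi}\,\Gamma_\varphi(y)\big|\le CW\min\{1,e^\varphi D(\varphi)\}.\tag{5.6}$$

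*Moreover $\rho(\cdot,0)\le\bar\rho$, with equality for $|x|\ge4\ell$.*

*Proof.* **Size.** We have $\rho(x,t)=\rho(X(0),T)\exp\int_0^\tau\operatorname{div}u$. By (K1) and (5.2),

$$\Sigma(|X(0)|)\exp\Big(\gamma\int_0^\tau\operatorname{div}u\Big)=\Sigma(|x|)\,e^{-\gamma\varphi+O(D(\varphi))}.\tag{5.7}$$

Since $D(\varphi)\le(2\epsilon_0+\eta)(1+\varphi)$, we can fix $\epsilon_0$ so that every exponent $O(D(\varphi))$ in this proof has size at most $(1+\varphi)/20$.

By (5.3), trajectories with $|X(0)|\ge2\ell$ stay where $a=0$. Hence $c\le\rho^\sharp\le C$ outside $B_{2\ell}$, and $\rho(\cdot,T)^\gamma$ is comparable to $\Sigma$. Now (5.7) gives (5.4), and more precisely

$$\rho+\rho^\gamma\le C\Sigma e^{-19\varphi/20}.\tag{5.8}$$

**Initial value.** At $t=0$, $\rho$ is a weighted geometric mean of $\bar\rho$ and of

$$m(\Sigma\Gamma)^{1/\gamma}(X(0))\exp\int_0^T\operatorname{div}u .$$

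By (5.7) and (3.3), the $\gamma$-th power of this quantity is at most $3m^\gamma W(|x|,T)\le6m^\gamma\le\bar\rho^\gamma$. Its weight is $\chi(X(0))$, which vanishes for $|x|\ge4\ell$ by (5.3).

**Gradient.** Let $G=\nabla\log\rho$. Along backward trajectories,

$$\dot G=(\nabla u)^{\mathsf T}G+\nabla\operatorname{div}u=-aG_de_d+O(E|G|+|\nabla^2u|).$$

The first term on the right does not increase $|G|$. The Jacobian $J(s)$ of $x\mapsto X(s)$ satisfies $\dot J\le(a+CE)J$. Since $1-\frac d4+\frac14\le\frac34$, the quantity $Y=|X|^{1-d/4}J^{1/4}|G|$ satisfies

$$\dot Y\le\big(\tfrac34a+CE\big)Y+C|X|^{1-d/4}J^{1/4}|\nabla^2u| .$$

By (5.2), $\int_0^\tau(\frac34a+CE)\le\frac45\varphi+1$. Apply Grönwall's inequality, take the $L^4(S_r)$ norm in $x$, and change variables. With $\varphi=\varphi(r,\tau)$, this gives

$$[G(t)]_r\le Ce^{4\varphi/5}\sum_{|k|\le C(1+\varphi)}\Big([G(T)]_{2^kr}+\int_0^T[\nabla^2u]_{2^kr}\,dt\Big).$$

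The same calculation, run forward on trajectories where $a=0$, gives $[\nabla\log\rho^\sharp]_r\le C\psi(r)$ for $r\ge2\ell$. Thus $[G(T)]_r\le C\psi(r)$ for all $r$.

In the sum we have $\psi(2^kr)\le C\psi(r)$, because either $r\le\ell$ and $\psi(r)=1$, or $\varphi=0$. So (K2) gives

$$[G(t)]_r\le C\psi(r)(1+\varphi)e^{4\varphi/5}.$$

Multiply by (5.8) and use $\frac{19}{20}-\frac45>\frac18$. Since also $[\nabla\theta]_r\le Cr^{1/4}$, this proves (5.5).

**Angular shape.** Let $|x|<\ell$. Then $|X(0)|<2\ell$, so $\chi(X(0))=1$. Put

$$Q(s)=\big(X'(s),\,e^{-\varphi(|X(s)|,s)}X_d(s)\big).$$

By (5.1) and (5.2), $|\dot Q|\le Ce^\varphi|Q|(E+|\dot\varphi-a|)$. Since $|\nabla\Gamma(Q)|\le C/|Q|$,

$$|\Gamma_\varphi(x)-\Gamma(X(0))|\le Ce^\varphi D(\varphi).$$

Also $|\theta-\bar\theta(0)|\le\eta$ and $|\Gamma_\varphi(x)-\Gamma_\varphi(\Psi(x))|\le Ce^\varphi\ell$. With (5.7), these bounds give (5.6) when $e^\varphi D(\varphi)\le1$. Otherwise each term on the left of (5.6) is at most $CW$. ∎

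By (3.3) and (5.4), the functions $\rho$, $\rho^{-1}$ and $\rho^\gamma$ are at most $C|x|^{-CT}$. Morrey's inequality gives $|u|\le C|x|^{1-d/5}$. Using (5.5), (1.3) and the continuity equation, we obtain, uniformly on $[0,T]$,

$$\|(\rho,\rho^{-1},\rho^\gamma)\|_{20}+\|(\rho_t,(\rho^\gamma)_t)\|_4+\|\nabla P\|_p\le C,\qquad \|\nabla P\|_{5/2}\le C\ \text{ if }d=3.\tag{5.9}$$

## 6. The parabolic equations, solved forward

Put

$$\varrho=\operatorname{diag}(\rho,c_v\rho,1),\qquad \mathcal A=\operatorname{diag}(-L,\ 1-\kappa\Delta,\ 1+\nu\operatorname{curl}\operatorname{curl}).$$

With (1.2), the operator $\mathcal A$ comes from a symmetric coercive form on $V$. The last three equations of (1.1) read $\varrho Z_t+\mathcal AZ=\mathcal F-(\nabla P,0,0)$. Here $\mathcal F=\mathcal F(\rho,Z)$ is a sum of terms of the types

$$\rho\,u\cdot\nabla Z,\qquad P\operatorname{div}u,\qquad Z\,\nabla Z,\qquad \nabla Z\,\nabla Z,\qquad Z .$$

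Its velocity component $\mathcal F_u$ has no term $\nabla Z\,\nabla Z$. By (4.1), (K0) and (5.9),

$$\|\mathcal F\|_{L^\infty L^{5/2}}+\|\mathcal F_u\|_{L^\infty L^4}+\|P_t\|_{L^2L^2}\le C,\qquad \|\mathcal F_t\|_{L^2L^{5/4}}\le CM .\tag{6.1}$$

Given $Z\in\mathcal K$, define $\hat Z=(\hat u,\hat\theta,\hat H)$ by the linear problem

$$\varrho\hat Z_t+\mathcal A\hat Z=\mathcal F-(\nabla P,0,0)\ \text{ in }V',\qquad \hat Z(0)=(u_0,\bar\theta,\bar H).\tag{6.2}$$

Here $u_0=\bar u$ if $d=3$. If $d=2$, then

$$u_0=\bar u+L^{-1}\nabla\big(P(0)-R\bar\rho^\gamma\bar\theta\big),$$

and Lemma 7 gives $\|u_0-\bar u\|_{H^1}\le C\ell$. The magnetic component of $\mathcal F$ is $\operatorname{curl}(u\times H)+H$. It is orthogonal to gradients, so the divergence constraint produces no Lagrange multiplier.

**Proposition 8.** *For suitable $M,\zeta_*,\vartheta$ and all small $T$, problem (6.2) has a unique solution in $H^1(0,T;V)$, and $\hat Z\in\mathcal K$.*

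*Proof.* **Existence and (K0).** By (5.9), (6.1) and the choice of $u_0$,

$$\big\|\varrho^{-1/2}\big(\mathcal F-(\nabla P,0,0)-\mathcal A\hat Z\big)(0)\big\|_2\le C .\tag{6.3}$$

Use Galerkin approximations for $\hat Z-\hat Z(0)$. The mass matrices are positive definite and Lipschitz in time. By (6.3), $\|\sqrt\varrho\,\hat Z_t(0)\|_2\le C$. Differentiating in time gives

$$\frac12\frac d{dt}\|\sqrt\varrho\,\hat Z_t\|_2^2+\langle\mathcal A\hat Z_t,\hat Z_t\rangle=\int\Big(\mathcal F_t\cdot\hat Z_t+P_t\operatorname{div}\hat u_t-\frac12\varrho_t\hat Z_t\cdot\hat Z_t\Big).\tag{6.4}$$

Since $\|\rho^{-1}\|_1\le C$, every $z\in H^1$ satisfies

$$\|z\|_5\le\|z\|_1^{1/25}\|z\|_6^{24/25}\le C\|\sqrt\varrho\,z\|_2^{1/25}\|z\|_{H^1}^{24/25}.\tag{6.5}$$

Let $\mathcal N=\|\sqrt\varrho\,\hat Z_t\|_{L^\infty L^2}+\|\hat Z_t\|_{L^2H^1}$. Then $\|\hat Z_t\|_{L^2L^5}\le CT^{1/50}\mathcal N$, and (6.4) yields

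$$\mathcal N^2\le C+C(1+MT^{1/50})\mathcal N+CT^{1/25}\mathcal N^2 .$$

For small $T$ it follows that

$$\mathcal N\le C,\qquad \|\hat Z_t\|_{L^2L^5}\le CT^{1/50}.\tag{6.6}$$

These bounds pass to the limit. Uniqueness follows by testing the equation for a difference of solutions with its time derivative.

We have $\|\rho z\|_p\le C\|\sqrt\rho\|_{40}\|\sqrt\rho\,z\|_2$. Elliptic regularity therefore gives $\|(\hat u,\hat\theta)\|_{W^{2,p}}+\|\hat H\|_{H^2}\le C$. None of these constants depends on $M$, so we can fix $M$ such that (K0) holds for $\hat Z$.

**(K2).** Apply Lemma 4 to $\hat u$ with $N=C\psi W$ and $F=\rho\hat u_t-\mathcal F_u$. This is allowed by (5.5) and (3.3). By (5.9) and (6.6),

$$\Lambda(t)\le C(1+\|\hat u_t\|_5),\qquad \|\Lambda\|_{L^2(0,T)}\le CT^{1/50}.$$

Then (2.2) and (3.3) give

$$\int_0^T[\nabla^2\hat u]_r\,dt\le C\psi(r)\int_0^T(W+\Lambda)\,dt\le\eta\,\psi(r).$$

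**(K1).** The region $|y|>\ell$ contributes at most $C\sum_{\ell\le2^k\ell\le r_0}\psi(2^k\ell)\le C$ to $A$. In particular $|A(r)|\le C$ for $r\ge\ell$.

For $r<\ell$, integrate by parts using (2.1) and $P\le CW$:

$$A_j(r)=\frac{2\mu}{\beta_j}\int_{r<|y|<\ell}\tilde P\,\partial_jh\,dy+O(1+W).$$

Insert (5.6). For $j<d$ the main term vanishes by parity. For $j=d$ it equals

$$-\omega\int_r^\ell\Sigma e^{-\gamma\varphi}k(\varphi)\,\frac{dr'}{r'}=-a,$$

by (3.2). In the error term, change variables from $r'$ to $\xi=\zeta(r',\tau)$. By (3.1), the error is at most

$$\frac C\tau\int_0^\zeta\frac{\min\{1,\,e^{\Phi(\xi)}D(\Phi(\xi))\}}{(1+\xi)^2}\,d\xi .\tag{6.7}$$

On the other hand, (3.1) gives $a\ge\frac c\tau\int_0^\zeta(1+\xi)^{-2}d\xi$. For $\xi\le\min(\zeta,\zeta_*)$, the exponential form of $\epsilon$ gives $D(\Phi(\xi))\le2\epsilon(\varphi)/\vartheta+\eta$. For $\xi>\zeta_*$, bound the minimum by one. Thus (6.7) is at most

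$$C_1\Big(e^{s_*}\frac{\epsilon(\varphi)}\vartheta+\frac{\mathbf 1_{\zeta>\zeta_*}}{\zeta_*}+\eta\Big)a,$$

where $C_1\ge1$ is independent of $\zeta_*$ and $\vartheta$.

Choose $\zeta_*=4C_1/\epsilon_0$, and then $\vartheta=4C_1e^{s_*}$. Recall that $\epsilon(\varphi)=\epsilon_0$ when $\zeta>\zeta_*$. Using (2.3) and $W\le1+C\alpha a$, we conclude that

$$|\nabla\hat u+a\,e_d\otimes e_d|\le\big(\tfrac12\epsilon(\varphi)+\eta\big)a+C(1+\Lambda(t)).$$

Since $\epsilon(\varphi)\ge\epsilon(0)>0$, this is (K1) for small $T$. ∎

## 7. Proof of Theorem 1

**Fixed point.** Suppose $Z^n\to Z$ in $\mathcal K$. Interpolation with (K2) gives $u^n\to u$ in $L^1_tC^1$ away from the origin. By (5.2) and (5.3), the trajectories used to define $\rho^n(x,t)$ stay away from the origin, uniformly in $n$. Hence $\rho^n\to\rho$ pointwise.

By dominated convergence, $\rho^n$ and $P^n$ converge in $L^{20}$ at every time. Every limit point of $\hat Z^n$ in $\mathcal K$ therefore solves (6.2) for $Z$, and so equals $\hat Z$. Thus $Z\mapsto\hat Z$ is continuous. Schauder's theorem gives a fixed point, which solves (1.1)–(1.2) on $(0,T)$.

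**Regularity before time $T$.** Fix $T'<T$. For $t\le T'$ and $r<\ell$, (3.1) gives

$$W\le C\Sigma(1+\zeta)^{-2}\le C_{T'}(r/\ell)^\alpha .$$

By (5.4), $\rho$ is bounded and tends to zero at the origin. Since $d/q-1=-\alpha/2$, (5.5) and (1.3) give $\|\nabla\rho\|_{L^q(S_r)}\le C_{T',\ell}\,r^{\alpha/2}$. Summing over dyadic $r$ shows that $\rho\in L^\infty(0,T';W^{1,q})$.

Now (6.6) and elliptic regularity give $Z\in L^\infty H^2$ and $u,H\in L^2W^{2,q}$. The quadratic heat sources then lie in $L^2L^q$, so $\theta\in L^2W^{2,q}$. The transport equation gives $\rho\in C_tW^{1,q}$.

Multiplication by a $W^{1,q}$ function is bounded on $H^1$. Hence $\varrho Z_t\in L^2V\cap H^1V'\subset C_tL^2$, and so $Z\in C_tH^2$. The solution is strong on $[0,T']$.

**Properties (a)–(c).** Lemma 7 and (6.2) give the assertions about the data, and (6.3) gives the compatibility conditions. Part (c) follows from (5.4) and (4.1). The upper bound in (b) follows from (5.4) and (3.3). For the lower bound, evaluate (5.4) at the radius where $\zeta=1$. There

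$$\rho^\gamma\ge c\,\Sigma=c\Big(1+\frac\alpha{\omega(T-t)}\Big).$$

**Uniqueness.** Let $(\rho',Z')$ be any strong solution on $[0,T']$. Put $\sigma=\rho'-\rho$ and $z=Z'-Z$. Then

$$\sigma_t+\operatorname{div}(\sigma u')=-\operatorname{div}(\rho(u'-u)),$$

$$\varrho z_t+\mathcal Az=\mathcal F'-\mathcal F-(\nabla(P'-P),0,0)-(\varrho'-\varrho)Z'_t .$$

Let $C'$ denote constants that depend on our solution on $[0,T']$ and on $\sup_t(\|\rho'\|_\infty+\|Z'\|_{W^{1,5}})$. We have

$$\|\mathcal F'-\mathcal F\|_{5/4}\le C'(\|\sigma\|_2+\|z\|_{H^1}),\qquad \|P'-P\|_2\le C'(\|\sigma\|_2+\|z\|_5).$$

Test the two equations with $\sigma$ and $z$, and absorb $\|z\|_{H^1}^2$ using (6.5). This gives

$$\frac d{dt}\big(\|\sigma\|_2^2+\|\sqrt\varrho\,z\|_2^2\big)\le C'\big(1+\|\nabla u'\|_\infty+\|Z_t'\|_{H^1}^2\big)\big(\|\sigma\|_2^2+\|\sqrt\varrho\,z\|_2^2\big).\tag{7.1}$$

The coefficient is integrable in time, so Grönwall's inequality gives uniqueness. ∎

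## 8. Proof of Theorem 3

Apply Theorem 1 to $(\bar\rho,\bar Z)=(1,0,1,0)$. Choose $T\le\varepsilon$ so that $q\le q_0$, and $\ell$ so that $\|\rho_0-1\|_2\le\varepsilon/2$. Choose $T'<T$ with $\|\rho(T')\|_\infty>\hat\rho$.

Take $\rho_0^n\in C^\infty(\overline\Omega)$ with $\rho_0<\rho_0^n\le2$ and $\rho^n_0\to\rho_0$ in $W^{1,q}$. If the theorem were false, then for all large $n$ the data $(\rho_0^n,0,1,0)$ would have strong solutions $(\rho^n,Z^n)$ on $[0,T']$ with $\rho^n\le\hat\rho$.

Let $t_n\le T'$ be the largest time such that

$$\delta_n(t_n)\le1,\qquad \delta_n(t):=\sup_{[0,t]}\|Z^n-Z\|_{W^{1,5}}+\int_0^t\|\nabla(u^n-u)\|_\infty .$$

Work on $[0,t_n]$, with constants $C'$ independent of $n$. The flow formula and $\rho^n_0\ge\rho_0$ give $\|1/\rho^n\|_1\le C'$. So (6.5) holds for $\varrho^n$, uniformly in $n$. Put

$$y_n=1+\|\nabla\rho^n\|_q^2+\|\sqrt{\varrho^n}\,Z^n_t\|_2^2 .$$

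The equations give

$$\|u^n\|_{W^{2,q}}+\|\mathcal F^n_t\|_{5/4}\le C'\big(\sqrt{y_n}+\|Z^n_t\|_{H^1}\big),\qquad \|P^n_t\|_2\le C'\big(\sqrt{y_n}+\|Z^n_t\|_5\big),$$

$$\frac d{dt}\|\nabla\rho^n\|_q\le C'\big(\|\nabla u^n\|_\infty\|\nabla\rho^n\|_q+\|u^n\|_{W^{2,q}}\big).$$

Now use (6.4) for $Z^n$. In its last term, substitute $\rho^n_t=-\operatorname{div}(\rho^nu^n)$ and integrate by parts. This bounds that term by $C'\sqrt{y_n}\,\|Z_t^n\|_{H^1}$. Altogether,

$$y_n'+c\|Z^n_t\|_{H^1}^2\le C'(1+\|\nabla u^n\|_\infty)\,y_n .$$

The values $y_n(0)$ are bounded, because $\|\nabla P_0^n/\sqrt{\rho_0^n}\|_2\le\|\nabla P^n_0\|_{5/2}\|\rho_0^{-1/2}\|_{10}$. Hence $Z^n$ is bounded in $L^\infty H^2$, $Z^n_t$ in $L^2H^1$, and $u^n$ in $L^2W^{2,q}$.

By (7.1), $\|\rho^n-\rho\|_2+\|Z^n-Z\|_1\to0$ uniformly on $[0,t_n]$. Interpolation with the preceding bounds gives $\delta_n(t_n)\to0$. Therefore $t_n=T'$ for large $n$. It follows that $\rho(T')\le\hat\rho$, a contradiction. ∎

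## References

1. Y. Chen, Y. Chen, X. Wang, *Global well-posedness of full compressible magnetohydrodynamic system in 3D bounded domains with large oscillations and vacuum*, arXiv preprint, August 2022.
2. D. Hoff, J. Differential Equations 120 (1995).
3. X. Huang, J. Li, Z. Xin, Comm. Pure Appl. Math. 65 (2012).
4. X. Huang, J. Li, arXiv:1107.4655.
5. G. Cai, J. Li, Indiana Univ. Math. J. 72 (2023).
6. J. Li, B. Lü, X. Wang, arXiv:2207.00441.
7. A. Matsumura, T. Nishida, Comm. Math. Phys. 89 (1983).
8. M. Perepelitsa, Arch. Ration. Mech. Anal. 212 (2014).
9. X. Fan, J. Li, arXiv:2112.13708.
10. S. Wang, X. Zhong, arXiv:2601.11852.
11. F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, Ann. of Math. 196 (2022).
12. T. Buckmaster, G. Cao-Labora, J. Gómez-Serrano, Forum Math. Pi 13 (2025).
13. Y. Gu, X. Huang, arXiv:2612.07259.
14. Z. Xin, Comm. Pure Appl. Math. 51 (1998); Z. Xin, W. Yan, Comm. Math. Phys. 321 (2013).
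15. V. A. Vaigant, Dokl. Akad. Nauk 339 (1994).
16. Y. Cho, H. J. Choe, H. Kim, J. Math. Pures Appl. 83 (2004); Y. Cho, H. Kim, J. Differential Equations 228 (2006); J. Fan, W. Yu, Nonlinear Anal. Real World Appl. 10 (2009).
17. Y. Sun, C. Wang, Z. Zhang, arXiv:1001.1247.
18. X. Huang, J. Li, arXiv:1210.5930.
19. A. Kiselev, V. Šverák, Ann. of Math. 180 (2014).
20. T. M. Elgindi, Ann. of Math. 194 (2021).
21. F. Merle, Comm. Math. Phys. 129 (1990).
22. S. Agmon, A. Douglis, L. Nirenberg, Comm. Pure Appl. Math. 17 (1964).
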